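\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand\CC{{\mathbb C}}
\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\cH{\mathcal{H}}
\newcommand\cM{\mathcal{M}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\vf}{vf}
\DeclareMathOperator{\st}{st}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Disconnectedness and universality for hypersimplices]{Disconnectedness and universality\\ for subdivisions of hypersimplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the flip graph of the hypersimplex $\Delta(d,n)$ is disconnected for all $n\geq 997$ and $2\leq d\leq n-2$.
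We then study the moduli space of stable hyperplane arrangements, which is stratified by matroid subdivisions of $\Delta(d,n)$.
We prove that it is disconnected for $5\leq d\leq n-5$ and large $n$, with components in which no subdivision comes from a tropical linear space.
Moreover, its topology is universal: every finite simplicial complex is a homotopy retract of this space as soon as $d$ and $n-d$ are large enough.
\end{abstract}
\maketitle

\section{Introduction}
\noindent
A polytope can be cut into smaller polytopes in many ways, even if no new vertices are allowed.
Among these subdivisions the \emph{regular} ones, which are induced by lifting functions, have a simple global structure.
By a theorem of Gel$'$fand, Kapranov and Zelevinsky \cite{GKZ} they are the faces of the \emph{secondary polytope}.
In particular, any two regular triangulations are joined by a sequence of local moves, called \emph{flips}.
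Most large enumerations of triangulations proceed along such moves.
The monograph \cite{DRS} is our reference for this theory.

The picture may change once all subdivisions are admitted.
Santos found the first point configuration whose \emph{flip graph} is disconnected \cite{Santos:2000}, and the first disconnected toric Hilbert scheme \cite{Santos:2005}.
For the product of simplices $\Delta_{d-1}\times\Delta_{m-1}$ the flip graph is connected if $d\leq 4$, by results of Santos \cite{Santos:Cayley} and Liu \cite{Liu:tetra}.
Liu \cite{Liu} proved that it is disconnected for $d=5$ and large $m$.

This paper is about the \emph{hypersimplex} $\Delta(d,n)$, the convex hull of the $0/1$-vectors of length $n$ with $d$ ones.
Work on its subdivisions has concentrated on the regular ones.
Schr\"oter \cite{Schroeter} classified the multi-splits and enumerated further coarsest subdivisions by means of flips in products of simplices.
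Casabella, Joswig and Kastner \cite{CJK} computed the secondary fans of $\Delta(2,7)$ and $\Delta(3,6)$.
Non-regular triangulations exist \cite{DST}, and we ask how far they can be from the secondary polytope.
Liu's example does not answer this directly, as all two-dimensional faces of a hypersimplex are triangles.

The question is of particular interest for \emph{matroid subdivisions}, whose cells are matroid polytopes.
The regular ones are dual to tropical linear spaces.
Following Kapranov \cite{Kapranov} and Lafforgue \cite{Lafforgue}, Hacking, Keel and Tevelev \cite{HKT} constructed a projective scheme $\cM(d,n)$ that is stratified by matroid subdivisions of $\Delta(d,n)$, regular or not.
This is the \emph{moduli space of stable hyperplane arrangements}; see also Alexeev \cite{Alexeev}.
For $d=2$ it is the space $\overline{M}_{0,n}$ of stable rational curves, which is smooth, connected and simply connected.
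In higher rank it can be reducible \cite{HKT}, and its strata can be arbitrarily singular \cite{Lafforgue,KT}.
We are not aware of an earlier result that decides whether it is connected.

We prove three theorems.
In Section~\ref{sec:flips} we construct an explicit triangulation of $\Delta(2,501)$ with a set of edges that survives every sequence of flips.
It follows that the flip graph of $\Delta(d,n)$ is disconnected for all $2\leq d\leq n-2$ and $n\geq 997$, and we bound the number of components from below (Theorem~\ref{thm:flips}).
The idea of freezing a subcomplex of the boundary, and the use of orientations without directed triangles for this purpose, are due to Santos \cite{Santos:2005}.

In Section~\ref{sec:matroid} we relate $\cM(d,n)$ to the vertex figure of the hypersimplex, which is a product of simplices.
The tropical Stiefel map extends subdivisions of this product to matroid subdivisions \cite{HJS,FR}, and Schr\"oter \cite{Schroeter} reversed the extension for multi-splits.
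We realize both directions by morphisms, and the one towards the vertex figure is defined on the whole of $\cM(d,n)$.
Together with Liu's example this shows that $\cM(d,n)$ is disconnected for $5\leq d\leq n-5$ and large $n$.
The new components contain no regular matroid subdivision (Theorem~\ref{thm:moduli}).

Section~\ref{sec:universality} contains our strongest result.
Every finite simplicial complex is a homotopy retract of $\cM(d,n)$ for all sufficiently large $d$ and $n-d$.
The same holds for the toric Hilbert scheme of a product of two simplices (Theorem~\ref{thm:universal}).
Unlike the consequences of Mn\"ev's universality theorem mentioned above, this concerns the compact space itself and not one of its strata.

\section{Triangulations of the hypersimplex}\label{sec:flips}
\noindent
The aim of this section is a triangulation of the hypersimplex that cannot be flipped to a regular one.
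We will prescribe it on a few faces of low dimension and fill in the rest by pulling.

Subdivisions of a polytope $P$ use only vertices of $P$.
The \emph{refinement} of a subdivision by a lifting function $\omega$ replaces each cell by the regular subdivision that $\omega$ induces on it.
For a set $W$ of vertices, let $K(W)$ be the complex of those faces of $P$ whose vertices all lie in~$W$.

\begin{lemma}\label{lem:pull}
There is a subdivision of $P$ that contains $K(W)$, and in which each cell is an iterated pyramid, with apices outside $W$, over a possibly empty face in $K(W)$.
\end{lemma}
\begin{proof}
Order the vertices outside $W$.
We define a subdivision $\Pi(F)$ of each face $F$ by induction on the dimension, such that $\Pi(F)$ restricts to $\Pi(F')$ on every face $F'$ of $F$.
If $F\in K(W)$, then $\Pi(F)$ is trivial.
Otherwise let $v$ be the first vertex of $F$ outside $W$, and take the pyramids with apex $v$ over the cells of $\Pi(G)$, for all facets $G$ of $F$ that miss $v$.
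A face $F'$ that misses $v$ lies in one of these facets.
If $F'$ contains $v$, then $v$ is also the first vertex of $F'$ outside $W$.
In both cases the restriction to $F'$ is $\Pi(F')$.
\end{proof}

We fix such a subdivision.
Let $\Sigma$ be a subdivision of $K(W)$, that is, a choice of subdivisions of its faces that agree on intersections.
Subdividing the base of each pyramid according to $\Sigma$ yields a subdivision $\widehat\Sigma$ of $P$, the \emph{extension} of $\Sigma$.
Every affine dependence in a cell of $\widehat\Sigma$ is supported on its base, which is a cell of $\Sigma$.
Hence triangulations extend to triangulations, and extension commutes with refinement by a lifting function.

Let $L$ be a non-empty set of segments between vertices of $P$, none of which is an edge of $P$.
We call $L$ \emph{locked} if, for each $\delta\in L$, every triangulation that contains $L\setminus\{\delta\}$ also contains~$\delta$.

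\begin{lemma}\label{lem:locked}
The triangulations that contain a locked set form a union of connected components of the flip graph.
None of them is regular.
\end{lemma}
\begin{proof}
A flip on a circuit $(Z^+,Z^-)$ removes exactly the simplices that contain $Z^-$; see \cite[Section~1]{Santos:2005}.
The points are in convex position, so $Z^-$ has at least two elements.
Thus a flip removes at most one edge, and this implies the first claim.

Lift the endpoints of some $\delta\in L$ to height one and all other vertices to height zero.
As $\delta$ is not an edge of $P$, a generic perturbation gives a regular triangulation without $\delta$.
The second claim follows, since the regular triangulations are connected by flips.
\end{proof}

We turn to $\Delta(2,n)$ and write $ab$ for its vertex $e_a+e_b$.
A face is either a simplex or the hypersimplex $\Delta(2,C)$ with the vertices $ab$ for $a,b$ in a set $C\subseteq[n]$.
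If $C=\{a,b,c,e\}$, then this is an octahedron with the three diagonals $ab|ce$, $ac|be$ and $ae|bc$.
A triangulation contains exactly one of them, and this diagonal determines the triangulation of the octahedron.

\begin{lemma}\label{lem:rule}
Let $o,u,x,y,z\in[n]$ be distinct.
A triangulation of $\Delta(2,n)$ that contains $ox|uy$, $ox|uz$ and $ou|yz$ also contains $ox|yz$.
\end{lemma}
\begin{proof}
Suppose not.
By the symmetry between $y$ and $z$ we may assume that it contains
\begin{equation}\label{eq:cycle}
   ox|zu\ ,\quad ou|zy \quad\text{and}\quad oy|zx \enspace .
\end{equation}
Restrict it to the face $\Delta(2,\{o,u,x,y,z\})$.
The hyperplane on which the coordinates $o$ and $z$ sum to one separates the vertex $oz$ from $xu$, $uy$ and $yx$.
It meets the face in the prism spanned by the other six vertices.
The diagonals \eqref{eq:cycle} exclude $oz|xu$, $oz|uy$ and $oz|yx$.
Hence no simplex crosses the hyperplane, and the prism is triangulated.
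Its facet $\{ox,ou,oy\}$ lies in a tetrahedron whose fourth vertex is $zx$, $zu$ or $zy$.
This tetrahedron has the edge $ou|zx$, $oy|zu$ or $ox|zy$, respectively.
Each of these is excluded by \eqref{eq:cycle}.
\end{proof}

We need a finite structure in which the conclusion of Lemma~\ref{lem:rule} is always backed by its hypotheses.
Consider the set $D=\{1,2,4,8\}\subset\ZZ/15$.
It is closed under multiplication by $2$ and by $8=2^{-1}$.
No sum of two or three of its elements vanishes, since such a sum is an integer between $2$ and $24$ with at most three ones in its binary expansion.

For each $k\in[4]$ fix a bijection $\rho_k\colon[4]\setminus\{k\}\to\ZZ/3$.
For $i\in[4]$ let $V_i$ be the set of tuples $x=(x_k)_{k\in[4]\setminus\{i\}}$ with $x_k\in\ZZ/15$ and $x_k\equiv\rho_k(i) \pmod 3$.
Each $V_i$ has $125$ elements.
We define a directed graph $\Gamma$ on the disjoint union of the four sets.
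For $x\in V_i$ and $y\in V_j$ with $i\neq j$ it has the arc
\[
   x\to y \quad\text{if and only if}\quad y_k-x_k\in D \ \text{ for both } k\notin\{i,j\} \enspace .
\]

\begin{lemma}\label{lem:digraph}
The graph $\Gamma$ has no directed cycles of length two or three.
For each triangle $\{x,y,z\}$ with source $x$ there is a vertex $u$ with $x\to u$, $u\to y$ and $u\to z$.
\end{lemma}
\begin{proof}
Any three vertices have a coordinate $k$ in common.
So a short directed cycle would give a vanishing sum of two or three elements of $D$.

Let $x\in V_i$, $y\in V_j$ and $z\in V_k$, where we may assume $y\to z$, and let $l$ be the fourth index.
Put
\[
   u_k=8(x_k+y_k)\ ,\qquad u_j=8(x_j+z_j)\ ,\qquad u_i=2y_i-z_i \enspace .
\]
Modulo $3$ each entry is the negative sum of two distinct residues, and hence equals the third residue.
Therefore $u\in V_l$.
The six differences
\begin{gather*}
   u_k-x_k=y_k-u_k=8(y_k-x_k)\ ,\qquad u_j-x_j=z_j-u_j=8(z_j-x_j)\ ,\\
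   y_i-u_i=z_i-y_i\ ,\qquad z_i-u_i=2(z_i-y_i)
\end{gather*}
lie in $D$, and they provide the three arcs.
\end{proof}

Identify $[501]$ with the vertex set of $\Gamma$ together with one further element $o$.
Let $W$ consist of the vertices $ox$ of $\Delta(2,501)$, for all vertices $x$ of $\Gamma$, and the vertices $xy$, for all arcs $x\to y$.
Let $L$ be the set of the diagonals $ox|yz$, where $\{x,y,z\}$ is a triangle of $\Gamma$ with source $x$.

\begin{proposition}\label{prop:501}
The set $L$ is locked, and some triangulation of $K(W)$ contains it.
\end{proposition}
\begin{proof}
The graph $\Gamma$ has a triangle with $x\in V_1$, $y\in V_2$, $z\in V_3$.
Indeed, $D$ meets both non-zero classes modulo $3$.
So we may take $x_4,y_4,z_4$ in arithmetic progression with difference in $D$, and each other coordinate concerns only one arc.
Thus $L$ is not empty.
It is locked by Lemmas~\ref{lem:rule} and~\ref{lem:digraph}.

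A clique of $\Gamma$ has at most four elements, and each triangle lies in a clique of size four.
Hence every face in $K(W)$ that is not a simplex lies in $\Delta(2,C\cup\{o\})$ for a clique $C$ of size four.
The arcs order $C$ linearly, and we number its elements $1,2,3,4$ accordingly.
Lift the vertices $ox$ to height $0$ and the vertices $xy$ to height $-\min(x,y)$.
If $x<y,z$, then $ox|yz$ is strictly lower than the other two diagonals of its octahedron.
A generic perturbation therefore triangulates $\Delta(2,C\cup\{o\})$ with the diagonals prescribed by $L$.
Two such faces meet in a simplex or in an octahedron $\Delta(2,\{o,x,y,z\})$, so these triangulations agree on intersections.
\end{proof}

This leads to our first main result.

\begin{theorem}\label{thm:flips}
Let $2\leq d\leq n-2$ and $\max(d,n-d)\geq 499$, which holds for all $n\geq 997$.
Then the flip graph of $\Delta(d,n)$ is disconnected.
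It has at least $2^{\,c\binom{n}{d}/(d(n-d))}$ connected components, where $c>0$ is an absolute constant.
\end{theorem}
\begin{proof}
As $\Delta(d,n)\cong\Delta(n-d,n)$, we may assume $n-d\geq 499$.
Then $\Delta(2,501)$ is a face, and $L$ is locked in $\Delta(d,n)$ too.
Let $W_1,\dots,W_r$ be a maximal collection of images of $W$ under permutations of $[n]$ that are pairwise disjoint and not joined by edges of $\Delta(d,n)$.
These sets and their neighbors comprise at most $r|W|(d(n-d)+1)$ vertices.
Every image of $W$ contains one of these vertices.
Averaging over all permutations gives
\[
   r\,|W|^2\,(d(n-d)+1)\ \geq\ \binom{n}{d} \enspace .
\]
The graph of a face is connected, so $K(W_1\cup\dots\cup W_r)$ is the disjoint union of the complexes $K(W_t)$.
For $A\subseteq[r]$ triangulate $K(W_t)$ as in Proposition~\ref{prop:501} if $t\in A$, and by restricting a regular triangulation of $\Delta(d,n)$ otherwise.
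By Lemma~\ref{lem:locked} the extension contains the $t$-th copy of $L$ if and only if $t\in A$, and these $2^r\geq 2$ triangulations lie in distinct components.
\end{proof}

\begin{corollary}
The toric Hilbert scheme of $\Delta(d,n)$ is disconnected in the same range, with the same lower bound on the number of components.
\end{corollary}
\begin{proof}
Every triangulation of $\Delta(2,5)$ is unimodular, because the complete graph on five vertices has no two disjoint odd cycles; see \cite{DST}.
Each apex in Lemma~\ref{lem:pull} has lattice distance one from the opposite facets, since these are given by setting a coordinate to $0$ or $1$.
So the triangulations above are unimodular.
By Maclagan and Thomas \cite{MT}, the toric Hilbert scheme has at least as many components as there are flip components with a unimodular triangulation; see \cite[Section~1.4]{Santos:2005}.
\end{proof}

\section{Matroid subdivisions and vertex figures}\label{sec:matroid}
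\noindent
We now compare the moduli space of stable hyperplane arrangements with the toric Hilbert scheme of a product of simplices.
We work over $\CC$, and topological statements refer to complex points with the Euclidean topology.

Let $R$ be a finitely generated algebra with a positive multigrading.
We write $\Hilb(R)$ for the projective scheme of those homogeneous ideals whose quotient has dimension one in each degree in which $R$ is non-zero; see \cite{HS}.
An element of $R$ \emph{vanishes} at a point of $\Hilb(R)$ if it lies in the corresponding ideal.

Let $S$ be the homogeneous coordinate ring of the Grassmannian of $d$-planes in $\CC^n$.
We give the Pl\"ucker coordinate $p_B$ the degree $e_B=\sum_{b\in B}e_b$.
The space of Hacking, Keel and Tevelev is
\[
   \cM(d,n)\ =\ \Hilb(S) \enspace .
\]
Each of its points determines a matroid subdivision of $\Delta(d,n)$.
A product of Pl\"ucker coordinates is non-zero at the point if and only if the corresponding vertices lie in a common cell \cite[Section~3]{HKT}.
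Arrangements of $n$ hyperplanes in general position give the trivial subdivision.

Let $I=[d]$ be the set of \emph{rows} and $J=[n]\setminus I$ the set of \emph{columns}.
The vertex figure of $e_I$ is $\Delta_{d-1}\times\Delta_{n-d-1}$.
Its vertices are the edges of the complete bipartite graph $I\times J$, its faces are the complete bipartite subgraphs, and its circuits are the cycles.
Grade the ring $\CC[x]=\CC[x_{ij}\mid i\in I,\,j\in J]$ by row sums and column sums.
Then $\cH=\Hilb(\CC[x])$ is the \emph{toric Hilbert scheme} of this product.

The torus $(\CC^*)^{I\times J}$ acts on $\cH$.
As the product is unimodular, the fixed points are the Stanley--Reisner ideals $z(T)$ of its triangulations $T$; see \cite[Chapter~10]{Sturmfels}.
If $z(T)$ and $z(T')$ lie in the same connected component, then $T$ and $T'$ are connected by flips \cite{MT}.
Intersecting ideals with the polynomial ring of a face defines a \emph{restriction} morphism to the toric Hilbert scheme of that face.

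Let $\cH^\circ\subseteq\cH$ be the open subscheme on which no minor of the matrix $X=(x_{ij})$ vanishes.
It contains all points $z(T)$, since exactly one term of each minor is non-zero there.

\begin{proposition}\label{prop:morphisms}
There are morphisms $\vf\colon\cM(d,n)\to\cH$ and $\st\colon\cH^\circ\to\cM(d,n)$ such that $\vf\circ\st$ is the inclusion of $\cH^\circ$ in $\cH$.
\end{proposition}
\begin{proof}
Let $\kappa\colon S\to\CC[x]$ send $p_B$ to the corresponding maximal minor of $(\mathrm{Id}\,|\,X)$.
Define $\iota\colon\CC[x]\to S$ by $x_{ij}\mapsto\pm p_{I-i+j}$, with signs such that $\kappa\circ\iota$ is the identity.
Consider a degree $m$ of $S$ with coordinate sum $dr$.
Then $\kappa$ maps $S_m$ into $\CC[x]_{\bar m}$, where $\bar m$ has the row sums $r-m_i$ and the column sums $m_j$.
This map is injective, as the chart $p_I\neq0$ is dense in the Grassmannian.

For a degree $\mu$ of $\CC[x]$, the map $\iota$ sends $\CC[x]_\mu$ into a space $S_m$ with $\bar m=\mu$.
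Since $\kappa$ is injective on $S_m$ and $\kappa\circ\iota$ is the identity, $\iota\colon\CC[x]_\mu\to S_m$ is an isomorphism.
So the preimage under $\iota$ of an ideal in $\cM(d,n)$ is an ideal in $\cH$.
This holds over any base ring and defines~$\vf$.

Now let $R$ be the quotient of $\CC[x]$ at a point of $\cH^\circ$.
We claim that $S_m\to R_{\bar m}$ is onto for every degree $m$ of $S$.
Choose a monomial of degree $\bar m$ that is non-zero in $R$.
Its exponents form a bipartite multigraph of maximal degree at most $r$.
By K\H{o}nig's edge coloring theorem this is a union of $r$ matchings, some of which may be empty.
The monomial of each matching is non-zero in $R$, and so is the minor on the same rows and columns.
The two have equal degree and are therefore proportional in $R$.
Hence the product of these $r$ minors is non-zero in $R$.
It lies in the image of $S_m$, and the claim follows.

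Consequently the kernel of $S\to R[t]$, $p_B\mapsto t\,\kappa(p_B)$, is a point of $\cM(d,n)$.
By Nakayama's lemma the surjectivity holds for the universal family over $\cH^\circ$, so we obtain a morphism $\st$.
The last assertion follows from $\kappa\circ\iota=\mathrm{id}$.
\end{proof}

\begin{example}
Both $\cM(2,4)$ and $\cH$ are projective lines, and $\vf$ is an isomorphism.
The two triangulations of the square correspond to the two splits of the octahedron whose common cell contains $e_I$.
The third split separates $e_I$ from its antipode.
Its image is the only point outside~$\cH^\circ$.
\end{example}

We use the following result as a building block.

\begin{proposition}[{Liu \cite[Lemma~5.2 and the proof of Theorem~5.1]{Liu}}]\label{prop:liu}
For some $N$ there are a triangulation $T_0$ of $\Delta_4\times\Delta_{N-1}$ and a diagonal of a square face that is an edge of every triangulation in the flip component of $T_0$.
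\end{proposition}

In fact, Liu constructs a non-empty set of triangulations that is closed under flips, and all of whose members contain prescribed triangulations of certain $6$-cycles.
A triangulated $6$-cycle contains one of its two perfect matchings as a triangle, and any edge of this triangle will do.
His value of $N$ is about $4\cdot10^4$.
We call the square and its diagonal \emph{frozen}.
Let $Z_0$ be the connected component of $z(T_0)$ in the toric Hilbert scheme of $\Delta_4\times\Delta_{N-1}$.

\begin{lemma}\label{lem:frozen}
The monomial of the other diagonal of the frozen square vanishes on $Z_0$.
Moreover, $z(T)\notin Z_0$ for every regular triangulation $T$.
\end{lemma}
\begin{proof}
Suppose that this monomial is non-zero at $z\in Z_0$.
Choose a generic weight for which it is lighter than the frozen diagonal.
The limit of $z$ under the corresponding one-parameter subgroup retains the lightest non-zero monomial in each degree.
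It is a point $z(T)\in Z_0$ such that $T$ misses the frozen diagonal, which contradicts Proposition~\ref{prop:liu}.
The second claim holds because the regular triangulations are connected by flips, and some of them miss the frozen diagonal.
\end{proof}

\begin{theorem}\label{thm:moduli}
Let $5\leq d\leq n-5$ and $\max(d,n-d)\geq N$.
Then $\cM(d,n)$ is disconnected.
More precisely, it has a connected component in which the matroid subdivision of every point is non-regular.
\end{theorem}
\begin{proof}
The vertex figure has a face $\Delta_4\times\Delta_{N-1}$.
Let $f$ be the composition of $\vf$ with the restriction to this face.
The set $f^{-1}(Z_0)$ is open and closed.
It is not empty, since it contains $\st(z(\widehat{T_0}))$, where $\widehat{T_0}$ is an extension of $T_0$ to the vertex figure.

Let $q\in\cM(d,n)$ be a point whose subdivision is induced by a lifting function $\omega$.
In each degree, the Pl\"ucker monomials that are non-zero at $q$ are those of minimal $\omega$-weight.
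The same then holds for the monomials at $f(q)$.
So the limit of $f(q)$ under a generic one-parameter subgroup is $z(T)$ for a regular triangulation $T$.
Lemma~\ref{lem:frozen} shows that $f(q)\notin Z_0$.
This applies in particular to the arrangements in general position.
\end{proof}

\section{Universality}\label{sec:universality}
\noindent
A space $Y$ is a \emph{homotopy retract} of a space $M$ if there are continuous maps $Y\to M\to Y$ whose composition is homotopic to the identity.
In this section we use frozen squares to impose logical conditions on other squares, and we choose the conditions so that their solutions model a given simplicial complex.
That Boolean constraints can encode arbitrary homotopy types is a known phenomenon; see Schnider and Weber \cite{SW}.

We begin with two general observations on $\cH$.
We write $x_{ab}=x_{ba}$ for the variable of a row and a column, given in either order.
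Let $v^+,v^-$ be two rows or two columns.
At a point of $\cH$ we define a relation on the opposite side of the bipartite graph by
\[
   a\preceq_v b \quad\text{if and only if}\quad x_{v^+a}\,x_{v^-b} \text{ does not vanish.}
\]

\begin{lemma}\label{lem:order}
The relation $\preceq_v$ is a total preorder.
\end{lemma}
\begin{proof}
The only monomials in the degree of $x_{v^+a}x_{v^-b}$ are this one and $x_{v^+b}x_{v^-a}$.
So the relation is reflexive and total.
Let $a\preceq_v b\preceq_v c$ be distinct.
In the quotient ring each of the monomials
\[
   x_{v^+a}x_{v^+b}x_{v^-c}\ ,\qquad x_{v^+a}x_{v^+c}x_{v^-b}\ ,\qquad x_{v^+b}x_{v^+c}x_{v^-a}
\]
is a scalar multiple of its predecessor.
They are all the monomials of their degree.
Hence the first does not vanish, and $a\preceq_v c$.
\end{proof}

For a subdivision $\Sigma$ of the product of simplices let $z(\Sigma)\in\cH$ be the following point.
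The monomials that are not supported on a cell vanish, and the remaining monomials of each degree are equal.
This is a point of $\cH$ by unimodularity; see \cite[Section~1.4]{Santos:2005}.
Let $O(\Sigma)$ be the closure of the orbit of $z(\Sigma)$ under the positive torus $\RR_{>0}^{I\times J}$.
At each point of $O(\Sigma)$ the non-zero monomials of a given degree are supported on a single cell of $\Sigma$, and their ratios are positive.

\begin{lemma}\label{lem:orbit}
The space $O(\Sigma)$ is contractible.
If $\Sigma'$ is the refinement of $\Sigma$ by a lifting function, then $O(\Sigma')\subseteq O(\Sigma)$.
\end{lemma}
\begin{proof}
The values of the monomials in finitely many degrees embed $\cH$ equivariantly in a product of projective spaces \cite{HS}.
So $O(\Sigma)$ is the non-negative part of a projective toric variety, and the moment map identifies it with a polytope \cite[Chapter~6]{GKZ}.

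Let $\omega$ be the lifting function.
As $t\to 0$, the point $t^\omega\cdot z(\Sigma)$ converges.
The limit retains, in each degree, the lightest of the monomials supported on a cell of $\Sigma$.
By total unimodularity these are the monomials supported on a cell of $\Sigma'$.
Hence $z(\Sigma')\in O(\Sigma)$.
\end{proof}

Now let $Y$ be a finite simplicial complex on the vertex set $[\ell]$, where $\ell\geq2$.
After a barycentric subdivision we may assume that $Y$ is a flag complex.
We regard its points as vectors $y\in\RR_{\geq0}^\ell$ with coordinate sum one whose support is a face.

We define a graph $\Lambda$ whose \emph{nodes} lie on four levels.
Level $0$ consists of a root.
Level $1$ consists of the elements $s\in[\ell]$, each joined to the root.
For every non-edge $\{s,s'\}$ of $Y$ we add a path
\[
   s\ ,\quad (s,s')\ ,\quad \{s,s'\}\ ,\quad (s',s)\ ,\quad s'
\]
whose inner nodes lie on the levels $2$, $3$ and $2$.
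The graph $\Lambda$ has no $4$-cycles.
Replace each node $v$ by two rows $v^+,v^-$ if its level is even, and by two columns $v^+,v^-$ if its level is odd.
Replace each edge $uv$ by the four edges between $u^\pm$ and $v^\pm$.

At a point of $\cH$ we call the edge $uv$ \emph{active} if $x_{v^+u^-}x_{v^-u^+}$ does not vanish.
This is equivalent to $u^-\preceq_v u^+$, and also to $v^-\preceq_u v^+$.
We want to impose the following strict relations, which we call the \emph{rules}.
\begin{enumerate}
\item At the root $v$: $(s+1)^-\prec_v s^+$ for all $s\in[\ell]$, with indices modulo $\ell$.
\item At a node $v$ on level $1$ or $2$, with neighbor $u$ on the previous level: $w^-\prec_v u^-$ and $u^+\prec_v w^+$ for each neighbor $w$ on the next level.
\item At a node $v$ on level $3$, with neighbors $u$ and $w$: $u^+\prec_v w^-$ and $w^+\prec_v u^-$.
\end{enumerate}

For each rule $p\prec_v q$ take a new copy of the complete bipartite graph with $5$ rows and $N$ columns, equipped with the triangulation $T_0$.
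Identify its frozen square with the square on $v^+,v^-,p,q$, rows with rows, such that the frozen diagonal joins $v^+p$ and $v^-q$.
We call this copy a \emph{lock} at $v$, and we call its remaining rows and columns \emph{private}.
Let $W$ be the edge set of the resulting bipartite graph.
If $d$ and $n-d$ are large enough, then we may regard $W$ as a subset of $I\times J$.
Let $Z\subseteq\cH$ be the set of points whose restriction to every lock lies in $Z_0$.
It is open and closed, and by Lemma~\ref{lem:frozen} all rules hold on $Z$.

\begin{lemma}\label{lem:retraction}
There is a continuous map $g\colon Z\to Y$ such that $g(z)_s>0$ only if the edge from the root to $s$ is active at $z$.
\end{lemma}
\begin{proof}
Let $U_s\subseteq Z$ be the open set on which this edge is active.
At a point outside all $U_s$, the preorder of the root would satisfy $(s+1)^-\prec s^+\prec s^-$ for all $s$.
This contradicts Lemma~\ref{lem:order}, so the sets $U_s$ cover $Z$.

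Suppose that $U_s$ and $U_{s'}$ meet for a non-edge $\{s,s'\}$.
By the second group of rules an active edge makes the adjacent edges towards the next level active.
So both edges at the node $v=\{s,s'\}$ are active.
The third group gives $u^-\preceq_v u^+\prec_v w^-\preceq_v w^+\prec_v u^-$, a contradiction.
As $Y$ is flag, a partition of unity subordinate to the cover is the desired map.
\end{proof}

For the opposite direction we need the faces in $K(W)$.
Let $A_v$ be the set of common neighbors of $v^+$ and $v^-$.
It consists of the elements $u^\pm$ for the neighbors $u$ of $v$, and of private elements of the locks at $v$.
We call the face $\{v^+,v^-\}\times A_v$ the \emph{prism} of $v$.

\begin{lemma}\label{lem:faces}
Every face in $K(W)$ that is not a simplex lies in a lock or in a prism.
Two of these meet in a simplex, unless they are the prisms of adjacent nodes, or the prism of a node and a lock at that node.
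\end{lemma}
\begin{proof}
In a rule $p\prec_v q$ the elements $p$ and $q$ belong to distinct nodes, whose only common neighbor is $v$.
No other rule involves both $p$ and $q$.
Hence all common neighbors of $p$ and $q$ lie in the lock of this rule.

Consider a complete bipartite subgraph of $W$ with at least two rows and two columns.
If it has no private element, then one of its sides is a pair $\{v^+,v^-\}$, because $\Lambda$ has no $4$-cycles.
Otherwise one side contains a private element of the lock of a rule $p\prec_v q$, and the opposite side lies in this lock.
If the subgraph is not contained in the lock, then the opposite side has a common neighbor outside the lock.
So it has no private element and differs from $\{p,q\}$.
Thus it equals $\{v^+,v^-\}$.

For the second claim note that two locks never share two rows and two columns, and that only the locks at $v$ contain both $v^+$ and $v^-$.
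The prisms of two distinct nodes are disjoint unless the nodes are adjacent.
\end{proof}

A function $\phi\colon A_v\to\RR$ subdivides the prism of $v$, by lifting $v^+a$ to height $\phi(a)$ and $v^-a$ to height $0$.
The vertices $v^+a$ and $v^-b$ share a cell if and only if $\phi(a)\leq\phi(b)$, and the subdivision depends only on this preorder.
The triangulations of a prism correspond to the linear orders; see \cite[Section~6.2]{DRS}.

We attach such functions $\phi_v^y$ to each point $y\in Y$.
Put $\varepsilon=1/(4\ell)$.
An edge $uv$ of $\Lambda$ between the levels $k-1$ and $k$ is the last edge of a unique ascending path from the root.
If this path passes through $s\in[\ell]$, then we set
\[
   t_{uv}(y)\ =\ y_s-(4-k)\,\varepsilon \enspace .
\]
For the neighbors $u$ of a node $v$ we define
\[
   \phi_v^y(u^\pm)\ =\ \begin{cases}
      \pm\, t_{uv}(y) & \text{if $v$ is on level $1$ or $2$,}\\
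      \pm\min\bigl(t_{uv}(y),\,\varepsilon/2\bigr) & \text{if $v$ is on level $3$.}
   \end{cases}
\]
At the root $v$ we put $\phi^y_v(1^-)=0$ and
\[
   \phi_v^y(s^+)=\phi_v^y(s^-)+2t_{sv}(y)\ ,\qquad \phi_v^y((s+1)^-)=\phi_v^y(s^+)-2\varepsilon \enspace .
\]
This closes up cyclically, since $\sum_s t_{sv}(y)=1-3\ell\varepsilon=\ell\varepsilon$.

Each rule $p\prec_v q$ satisfies $\phi_v^y(p)<\phi_v^y(q)$.
This is immediate on the levels $0$, $1$ and $2$.
At a node $\{s,s'\}$ one of $y_s$ and $y_{s'}$ vanishes, so one of the two minima equals $-\varepsilon$, while the other is at most $\varepsilon/2$.

It remains to treat the private elements.
The triangulation of the lock of $p\prec_v q$ orders those of its elements that lie in $A_v$ linearly, with $p$ before $q$.
Fix numbers $\theta_a<2$ that increase strictly along this order, with $\theta_p=0$ and $\theta_q=1$, and put
\[
   \phi_v^y(a)\ =\ (1-\theta_a)\,\phi_v^y(p)+\theta_a\,\phi_v^y(q) \enspace .
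\]

\begin{lemma}\label{lem:family}
The functions $\phi_v^y$ on the prisms and the triangulation $T_0$ on the locks define a subdivision $\Sigma_y$ of $K(W)$.
If $y'\in Y$ is sufficiently close to $y$, then $\Sigma_{y'}$ is the refinement of $\Sigma_y$ by a lifting function on $I\times J$.
\end{lemma}
\begin{proof}
We check the intersections in Lemma~\ref{lem:faces}.
A prism and a lock agree by the choice of the numbers $\theta_a$.
The prisms of adjacent nodes $u$ and $v$ meet in a square, which both subdivide according to the sign of $t_{uv}(y)$.

Put $\psi_v=\phi_v^{y'}-\phi_v^y$.
If $y'$ is close to $y$, then the preorder of $\phi_v^{y'}$ arises from that of $\phi_v^y$ by breaking ties with $\psi_v$.
The locks are already triangulated.
So it suffices to find a lifting function $\omega$ with $\omega(v^+a)-\omega(v^-a)=\psi_v(a)$ for all nodes $v$ and all $a\in A_v$.
For a private element $a$ the two unknowns occur in no other equation.
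The remaining equations split into one system for each edge $uv$ of $\Lambda$, which prescribes the row and column differences of a $2\times2$ matrix.
This system is solvable if and only if
\begin{equation}\label{eq:compatible}
   \psi_v(u^+)-\psi_v(u^-)\ =\ \psi_u(v^+)-\psi_u(v^-) \enspace .
\end{equation}
Both sides equal $2(t_{uv}(y')-t_{uv}(y))$, unless one of the nodes, say $v$, is on level $3$ and $t_{uv}(y)\geq\varepsilon/2$.

In that case the other neighbor $w$ of $v$ has $t_{wv}(y)=-\varepsilon$.
The values of $\phi_v^y$ are then $(1+\theta_a)\varepsilon/2$ on the lock of $u^+\prec_v w^-$, and $(\theta_a-2)\varepsilon/2<0$ on the lock of $w^+\prec_v u^-$.
So $u^+$ is the only element of $A_v$ with the value $\varepsilon/2$.
As it takes part in no tie, we may change $\psi_v(u^+)$ without changing the refinement, and thereby achieve \eqref{eq:compatible}.
\end{proof}

We can now prove the main theorem.

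\begin{theorem}\label{thm:universal}
For every non-empty finite simplicial complex $Y$ there is a number $k$ with the following property.
If $d\geq k$ and $n-d\geq k$, then $Y$ is a homotopy retract of the moduli space $\cM(d,n)$, and of the toric Hilbert scheme of $\Delta_{d-1}\times\Delta_{n-d-1}$.
\end{theorem}
\begin{proof}
The case of a single point is trivial, so we may use the construction above.
The functions $\phi_v^y$ are piecewise linear in $y$.
Hence $Y$ has a triangulation such that $\Sigma_y$ is constant on the relative interior of each simplex $\tau$.
We call this subdivision $\Sigma_\tau$, and we may assume that all simplices have diameter less than $\varepsilon$.
If $\tau$ is a face of $\tau'$, then Lemmas~\ref{lem:family} and~\ref{lem:orbit} give $O(\widehat\Sigma_{\tau'})\subseteq O(\widehat\Sigma_\tau)$.
These spaces are contractible.
By induction over the skeleta of the barycentric subdivision we obtain a continuous map $f\colon Y\to\cH$ that sends the simplex of each chain $\tau_0\subset\dots\subset\tau_r$ into $O(\widehat\Sigma_{\tau_0})$.

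Let $\zeta$ be the torus element with the entries $\zeta_{ij}=\exp(\sqrt{-1}\cdot ij)$, and put $f'=\zeta\cdot f$.
The restriction of $f'(y)$ to each lock is the fixed point $z(T_0)$, so $f'(y)\in Z$.
We claim that $f'(y)\in\cH^\circ$.
The terms of a minor that are non-zero at $f(y)$ are matchings in a single cell of some $\widehat\Sigma_\tau$, and there is at least one.
Two of them differ by cycles, and all cycles of the cell lie in its base.
If the base has a cycle, then it lies in the prism of a node $v$, by Lemma~\ref{lem:faces}.
So there are at most two non-zero terms, and they differ by exchanging the partners of $v^+$ and $v^-$.
If there are two, then the ratio of their monomials is positive at $f(y)$.
At $f'(y)$ it is multiplied by $\exp(\pm\sqrt{-1}\,(i-i')(j-j'))$ for distinct rows $i,i'$ and distinct columns $j,j'$.
This number is not real.
Hence the two terms do not cancel, and the claim follows.

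Next we compare $g\circ f'$ with the identity.
Let $y$ lie in the simplex of the chain $\tau_0\subset\dots\subset\tau_r$, and suppose that $g(f'(y))_s>0$.
Then the edge from the root $v$ to $s$ is active at $f'(y)$.
So $v^+s^-$ and $v^-s^+$ share a cell of $\widehat\Sigma_{\tau_0}$.
This means $t_{sv}\geq0$ on $\tau_0$, that is, the $s$-th coordinate is at least $3\varepsilon$ there.
Both $y$ and $\tau_0$ lie in $\tau_r$, and therefore $y_s>0$.
Thus $g(f'(y))$ lies in the smallest face of $Y$ that contains $y$.
The linear homotopy connects $g\circ f'$ with the identity.

Extend $g$ to $\cH$ by a constant on the complement of the open and closed set $Z$.
This proves the statement for $\cH$.
By Proposition~\ref{prop:morphisms} the maps $\st\circ f'\colon Y\to\cM(d,n)$ and $g\circ\vf\colon\cM(d,n)\to Y$ also have the composition $g\circ f'$, which proves the statement for $\cM(d,n)$.
\end{proof}

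\begin{corollary}
Every finitely presented group is a retract of the fundamental group of a connected component of $\cM(d,n)$, if $d$ and $n-d$ are large enough.
Likewise, every finitely generated abelian group is a direct summand of the integral homology in any prescribed positive degree.
\end{corollary}

\begin{remark}
Several questions remain open.
The morphism $\vf$ cannot detect components of $\cM(3,n)$ or $\cM(4,n)$, since the corresponding products of simplices have connected flip graphs \cite{Santos:Cayley,Liu:tetra}.
We do not know whether these two moduli spaces are connected, nor whether Theorem~\ref{thm:universal} holds in a fixed rank.
Finally, the subdivisions constructed here refine the regular subdivision given by pulling one vertex.
So they do not decide whether the poset of all non-trivial subdivisions of a hypersimplex is connected.
\end{remark}

\end{document}
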